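# A short proof of strong convergence for the classical ensembles, with the Tracy–Widom exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Garza-Vargas and van Handel proved that the Gaussian ensembles converge strongly with matrix coefficients of dimension $e^{o(N)}$. We give a short proof of their theorem from first principles. On polynomials of degree less than $K$ in their own entries, the random matrices act as a free semicircular family, up to an error $O(K/N)$ in operator norm. One Chebyshev polynomial turns this into a tail bound. The proof improves the exponent $N\varepsilon^2$ to the optimal $N\varepsilon^{3/2}$. A separate section proves the same bound for $\mathrm O(N)$, $\mathrm U(N)$ and $\mathrm{Sp}(N)$.

## 1. Introduction

### 1.1 Results

Let $\mathbb F=\mathbb R,\mathbb C,\mathbb H$, with real dimension $\beta=1,2,4$. We view $M_N(\mathbb F)$ inside $M_n(\mathbb C)$, where $n=N,N,2N$.

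A GOE, GUE or GSE matrix is a self-adjoint element of $M_N(\mathbb F)$ whose real coordinates on and above the diagonal are independent centered Gaussians. Their variance is $2/(\beta N)$ on the diagonal and $1/(\beta N)$ above it. Let $G=(G_1,\dots,G_r)$ be independent matrices from one of these ensembles.

We use the standard model of a free semicircular family [NS]. The Fock space $\mathcal F$ has an orthonormal basis $(e_w)$ indexed by the words in the letters $1,\dots,r$, including the empty word. Put
$$\ell_ie_w=e_{iw},\qquad s_i=\ell_i+\ell_i^*.$$
For $w=i_1\cdots i_k$ write $s_w=s_{i_1}\cdots s_{i_k}$, and similarly for other tuples.

**Theorem A.** *Let $P\ne0$ be a noncommutative polynomial in $r$ variables, of degree at most $q$ (where $q\ge1$), with coefficients in $M_D(\mathbb C)$. For all $N,D\ge1$ and $0<\varepsilon\le1$,*
$$\mathbf P\big[\|P(G)\|\ge(1+\varepsilon)\|P(s)\|\big]\le120\,DN\,e^{-cN\varepsilon^{3/2}},\qquad \frac1c=16qr(6r)^q.$$

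Put $c'=c/2$, so that $c'\le1/120$. If $D\le e^{c'N\varepsilon^2}$, the right side is at most
$$\frac N{c'\varepsilon}\,e^{-c'N\varepsilon^2}.$$
This is the main theorem of Chen, Garza-Vargas and van Handel [CGV, Theorem 1.1], for all three ensembles. The dependence on $q$ and $r$ is no worse than that of their constant $1/c'=(Cr)^{2q}q^2$.

**Theorem B.** *Let $U_1,\dots,U_r$ be independent Haar matrices in $\mathrm O(N)$, $\mathrm U(N)$ or $\mathrm{Sp}(N)$. Let $u_1,\dots,u_r$ be the generators of the free group $F_r$, acting on $\ell^2(F_r)$ by left translation. Let $P$ be a $*$-polynomial of degree at most $q$ with coefficients in $M_D(\mathbb C)$ and $P(u)\ne0$. For all $N,D\ge1$ and $0<\varepsilon\le1$,*
$$\mathbf P\big[\|P(U)\|\ge(1+\varepsilon)\|P(u)\|\big]\le120\,DN\,e^{-cN\varepsilon^{3/2}},\qquad \frac1c=1152q^2r(2r)^q.$$

In the same way, this implies [CGV, Theorem 1.5], whose exponent is $N\varepsilon^2/\log^2(N\varepsilon^2)$.

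For $D=N^{O(1)}$, both theorems bound the norm by $1+O_{\mathbf P}\big((\log N/N)^{2/3}\big)$ times the free norm. This is the rate $N^{-2/3+o(1)}$ predicted in [CGV, §1.3.2], where the proved rate is $N^{-1/2+o(1)}$. The power $3/2$ in Theorem A cannot be lowered. Indeed, for GUE the probability that $\|G_1\|\ge2(1+N^{-2/3})$ stays bounded away from zero [TW].

### 1.2 Previous work

Strong convergence is due to Haagerup and Thorbjørnsen for GUE [HT], to Schultz for GOE and GSE [Sc], and to Collins and Male for Haar matrices [CM]. Pisier [Pi] treated $D=e^{o(N)}$ up to a constant factor. The sharp constant was obtained for various ranges of $D$ in [BBvH, BC, MS, Pa], and then for $D=e^{o(N)}$ in [CGV]. The rate $N^{-2/3+o(1)}$ was known in special cases, such as scalar quadratic polynomials [FKN].

The proof in [CGV] is the only one I know of the full theorem. It refines the polynomial method of [CGTV]. It uses the genus expansion, GOE–GSE duality, Rakhmanov's interpolation theorem, Bernstein's inequality, truncation, an expansion to all orders in distributions, and concentration of measure. The Haar case also uses Weingarten calculus.

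Three recent papers give short arguments for related statements.

- Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [BKNPW] let a Gaussian matrix act on Hermite polynomials of low degree and split it into creation and annihilation parts. They obtain Khintchine and Lehner-type norm bounds for linear pencils.
- Collins and Yamagishi [CY] use Gaussian comparison to bound linear pencils, under a positivity assumption on the coefficients.
- Shlyakhtenko [Sh, §4.3] proves qualitative strong convergence for matrices whose entries are deformed Gaussian operators, with deformation parameter in $(-1,1)$. He uses approximate Cuntz relations and the universal property of the Cuntz–Toeplitz algebra. Classical Gaussians are the excluded endpoint $1$.

Norm bounds for pencils do not by themselves give Theorem A, since the linearization of [HT] requires control of the whole spectrum.

### 1.3 What is new, and what is borrowed

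The proof of Theorem A is contained in Section 2. It uses basic facts about Hermite polynomials, Cauchy–Schwarz, the polar decomposition and Markov's inequality. It needs none of the tools listed above for [CGV], no linearization, and not even weak asymptotic freeness. The three ensembles are treated at once.

The Hermite setting and the Cauchy–Schwarz estimate in Lemma 1 appear in [BKNPW, §2 and Proposition 1.3]. The use of Cuntz relations is shared with [Sh]; see also [GK]. Correcting such relations by polar decomposition is classical [DN], as is the Wold decomposition [Po]. The coefficient estimate (4) is a version of one in [CGV, §4.1]. Chebyshev polynomials are a familiar tool at the spectral edge [FS]. Everything we need from these sources is proved below.

To my knowledge, three things are new:

1. the quantitative free model for low degrees (Lemma 2), which handles all polynomials and all $D$ at once;
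2. the exponent $N\varepsilon^{3/2}$ for arbitrary $P$;
3. the corresponding model for Haar matrices (Section 3).

## 2. Proof of Theorem A

Inner products are linear in the second variable. We will use the following form of the polar decomposition in finite dimensions. It follows from $|\sqrt t-1|\le|t-1|$.

> **(P)** If $\|R^*R-1\|\le\delta<1$, then $V=R(R^*R)^{-1/2}$ is an isometry and $\|V-R\|\le\delta$.

### Step 1. Approximate Cuntz relations

Write $G_i=\sum_ax_aA_{ia}$, where $x=(x_a)$ is the standard Gaussian vector of all the normalized real coordinates of $G_1,\dots,G_r$.

For each $i$, the nonzero matrices $A_{ia}$ are self-adjoint and Hilbert–Schmidt orthogonal. Their squared norms equal $2n/(\beta N^2)\le2/N$. Also $\mathbf E\,G_iG_j=\delta_{ij}(N-1+2/\beta)/N$. Hence
$$\Big\|\sum_aA_{ia}^*A_{ja}-\delta_{ij}\Big\|\le\frac1N,\qquad \Big\|\sum_ac_aA_{ia}\Big\|_{\rm HS}^2\le\frac2N\sum_a|c_a|^2\quad(c_a\in\mathbb C).\tag{1}$$
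We use nothing else about the three ensembles.

Let $\mathcal H$ be the space of $\mathbb C^n$-valued polynomials in $x$, with inner product $\mathbf E\langle f(x),f'(x)\rangle$. Let $\mathcal H_{\le k}$ consist of those of degree at most $k$. The space $\mathcal H_k=\mathcal H_{\le k}\ominus\mathcal H_{\le k-1}$ is spanned by the Hermite polynomials of degree $k$, with vector coefficients.

The derivative $\partial_a$ maps $\mathcal H_k$ to $\mathcal H_{k-1}$. Its adjoint $\partial_a^*=x_a-\partial_a$ maps $\mathcal H_k$ to $\mathcal H_{k+1}$. We have the standard identities
$$\partial_a\partial_b^*=\delta_{ab}+\partial_b^*\partial_a,\qquad \sum_a\|\partial_af\|^2=k\|f\|^2\quad(f\in\mathcal H_k).\tag{2}$$
As a multiplication operator on $\mathcal H$,
$$G_i=L_i+L_i^*,\qquad L_i=\sum_aA_{ia}\partial_a^*.$$

**Lemma 1.** *For any matrices $A_{ia}$ satisfying (1), self-adjoint or not,*
$$\|L_i^*L_j-\delta_{ij}\|\le\frac{2k+1}N\quad\text{on }\mathcal H_k.$$

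*Proof.* Let $f,f'\in\mathcal H_k$. Put $y_b=\partial_bf(x)$ and $y'_a=\partial_af'(x)$, which are random vectors in $\mathbb C^n$. By (2),
$$\langle L_if,L_jf'\rangle=\Big\langle f,\sum_aA_{ia}^*A_{ja}f'\Big\rangle+\mathbf E\sum_{a,b}\langle A_{ia}y_b,A_{jb}y'_a\rangle.$$
The first term is within $\|f\|\|f'\|/N$ of $\delta_{ij}\langle f,f'\rangle$.

For the second term, define for $1\le\mu,\nu\le n$ the matrices
$$Y_\mu=\sum_b\overline{y_b(\mu)}\,A_{jb},\qquad Y'_\nu=\sum_a\overline{y'_a(\nu)}\,A_{ia}.$$
Expand $y_b$ and $y'_a$ in the standard basis of $\mathbb C^n$. Cauchy–Schwarz and (1) give
$$\begin{aligned}
\Big|\sum_{a,b}\langle A_{ia}y_b,A_{jb}y'_a\rangle\Big|
&=\Big|\sum_{\mu,\nu}\langle Y'_\nu e_\mu,Y_\mu e_\nu\rangle\Big|\\
&\le\Big(\sum_\nu\|Y'_\nu\|_{\rm HS}^2\Big)^{1/2}\Big(\sum_\mu\|Y_\mu\|_{\rm HS}^2\Big)^{1/2}\\
&\le\frac2N\Big(\sum_a\|y'_a\|^2\Big)^{1/2}\Big(\sum_b\|y_b\|^2\Big)^{1/2}.
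\end{aligned}$$
By Cauchy–Schwarz and (2), the expectation of this is at most $(2k/N)\|f\|\|f'\|$. ∎

### Step 2. The free model

We write $s_i$ also for $s_i\otimes1$ acting on $\mathcal F\otimes\mathcal W$, and likewise for $\ell_i$.

**Lemma 2.** *Let $K\ge1$ be an integer with $\eta:=4rK/N\le1$. There are a Hilbert space $\mathcal W$ and an isometry $J:\mathcal H_{\le K}\to\mathcal F\otimes\mathcal W$ such that, for all $i$,*
$$\|JG_i-s_iJ\|\le\eta\quad\text{on }\mathcal H_{\le K-1}.$$

*Proof.* For $0\le k<K$, consider
$$R:\mathcal H_k^{\oplus r}\to\mathcal H_{k+1},\qquad R(f_1,\dots,f_r)=\sum_iL_if_i.$$
The blocks of $R^*R$ are the $L_i^*L_j$. So Lemma 1 gives $\|R^*R-1\|\le2rK/N=\eta/2$. By (P), $R$ is within $\eta/2$ of an isometry.

Take the $r$ components of this isometry, and form the direct sum over $k$. We get isometries
$$V_1,\dots,V_r:\mathcal H_{\le K-1}\to\mathcal H_{\le K}.$$
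They have orthogonal ranges, map $\mathcal H_k$ into $\mathcal H_{k+1}$, and satisfy $\|V_i-L_i\|\le\eta/2$. Therefore $\|G_i-V_i-V_i^*\|\le\eta$ on $\mathcal H_{\le K-1}$.

Put $\mathcal W_0=\mathcal H_0$ and $\mathcal W_k=\mathcal H_k\ominus\bigoplus_iV_i\mathcal H_{k-1}$ for $1\le k\le K$. Induction on $k$ gives the orthogonal decomposition
$$\mathcal H_k=\bigoplus_{|w|\le k}V_w\mathcal W_{k-|w|}\qquad(k\le K).$$
Let $\mathcal W=\bigoplus_{k\le K}\mathcal W_k$, and define the isometry $J$ on these summands by $J(V_w\xi)=e_w\otimes\xi$.

Then $JV_i=\ell_iJ$ on $\mathcal H_{\le K-1}$. Since $V_i^*V_j=\delta_{ij}$ and $V_i^*\mathcal W=0$, we also have $JV_i^*=\ell_i^*J$. Thus $JG_i-s_iJ=J(G_i-V_i-V_i^*)$ on $\mathcal H_{\le K-1}$. ∎

### Step 3. Polynomials

Put $\rho=\|P(s)\|$ and $\Lambda=8r(6r)^q$.

**Lemma 3.** *If $K$ is an integer with $q\le K\le N/\Lambda$, then*
$$\|P(G)f\|\le\Big(1+\frac{\Lambda K}N\Big)\rho\,\|f\|\qquad\text{for all }f\in\mathbb C^D\otimes\mathcal H_{\le K-q}.\tag{3}$$

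*Proof.* Write $P=\sum_{|w|\le q}B_w\otimes t_w$ in the variables $t_1,\dots,t_r$. We first bound its coefficients. Define
$$\Phi_\emptyset=1,\qquad\Phi_i=t_i,\qquad\Phi_{ijw}=t_i\Phi_{jw}-\delta_{ij}\Phi_w.$$
By induction, $\Phi_w(s)e_\emptyset=e_w$. Also $\Phi_w$ is $t_w$ plus terms of lower degree, and its coefficients have absolute sum at most $2^{|w|}$.

We may therefore write $P=\sum_{|w|\le q}C_w\otimes\Phi_w$. Here $C_w$ is the $(w,\emptyset)$ block of $P(s)$, so $\|C_w\|\le\rho$. Hence
$$\sum_w\|B_w\|\le\sum_{k=0}^q(2r)^k\rho\le2(2r)^q\rho.\tag{4}$$
This holds regardless of $K$, and shows in particular that $\rho>0$.

Now take $J$ and $\eta$ from Lemma 2. Since $\|s_i\|\le2$ and $\eta\le1$, we have $\|G_i\|\le3$ on $\mathcal H_{\le K-1}$. The identity
$$JG_{iw}-s_{iw}J=(JG_i-s_iJ)G_w+s_i(JG_w-s_wJ)$$
gives, by induction on $|w|$,
$$\|JG_w-s_wJ\|\le(3^{|w|}-2^{|w|})\eta\quad\text{on }\mathcal H_{\le K-|w|}.$$
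Tensor with $B_w$, sum over $w$, and use (4). On $\mathbb C^D\otimes\mathcal H_{\le K-q}$ we obtain
$$\|(1\otimes J)P(G)-P(s)(1\otimes J)\|\le2(6r)^q\eta\rho=\frac{\Lambda K}N\rho.$$
Since $J$ is an isometry, (3) follows. ∎

### Step 4. The tail bound

First suppose that $P$ is self-adjoint, and put $X=P(G)$. Note that $c=1/(2q\Lambda)$. We may assume $cN\varepsilon\ge1$, since otherwise the claimed bound exceeds $1$. Set
$$m=\lfloor cN\varepsilon\rfloor-1,\qquad K=(m+1)q,\qquad\rho'=(1+\varepsilon/2)\rho.$$
Then $\Lambda K/N\le\varepsilon/2$.

Let $\hat X$ be the compression to $\mathbb C^D\otimes\mathcal H_{\le mq}$ of multiplication by $X$. It is self-adjoint, and $\|\hat X\|\le\rho'$ by (3). The entries of $X$ have degree at most $q$. So $\hat X^j\xi=X^j\xi$ for every constant vector $\xi\in\mathbb C^{Dn}$ and every $j\le m$.

Let $T_m$ be the Chebyshev polynomial, defined by $T_m(\cos\theta)=\cos m\theta$. Since $|T_m|\le1$ on $[-1,1]$, summing over an orthonormal basis of $\mathbb C^{Dn}$ gives
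$$\mathbf E\operatorname{Tr}T_m(X/\rho')^2=\sum_\xi\|T_m(\hat X/\rho')\xi\|^2\le Dn.$$

If $\|X\|\ge(1+\varepsilon)\rho$, then $X/\rho'$ has an eigenvalue of modulus at least $1+\varepsilon/3\ge\cosh(\sqrt\varepsilon/2)$. Since $|T_m(\pm\cosh\theta)|=\cosh m\theta$, it follows that $\operatorname{Tr}T_m(X/\rho')^2\ge\frac14e^{m\sqrt\varepsilon}$. Markov's inequality and $m\ge cN\varepsilon-2$ now give
$$\mathbf P\big[\|X\|\ge(1+\varepsilon)\rho\big]\le4Dn\,e^{-m\sqrt\varepsilon}\le4e^2Dn\,e^{-cN\varepsilon^{3/2}}.$$

For general $P$, apply this to $\begin{pmatrix}0&P\\P^*&0\end{pmatrix}$. This doubles $D$ and changes neither norm. Since $n\le2N$ and $16e^2<120$, Theorem A is proved. ∎

## 3. Proof of Theorem B

We need an analogue of Lemma 2. We obtain it from an approximate ping-pong structure, which we control with Lemma 1.

Let $\Gamma\subset M_N(\mathbb F)$ be the compact group in question. The indices $g,h$ range over $\{\pm1,\dots,\pm r\}$, with $U_{-g}=U_g^*$ and $u_{-g}=u_g^*$.

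Let $\mathcal K_{\le k}$ consist of the restrictions to $\Gamma^r$ of the $\mathbb C^n$-valued polynomials of degree at most $k$ in the real coordinates of $M_N(\mathbb F)^r$. We use the $L^2$ inner product of Haar measure. Put $\mathcal K_k=\mathcal K_{\le k}\ominus\mathcal K_{\le k-1}$ and $\mathcal K=\bigcup_k\mathcal K_{\le k}$.

### 3.1 The ping-pong projections

Multiplication by $U_g$ and its adjoint both raise the degree by at most one. So $U_g\mathcal K_k\subset\mathcal K_{k-1}\oplus\mathcal K_k\oplus\mathcal K_{k+1}$.

The middle component vanishes by parity. Indeed, the unitary $f(U)\mapsto f(-U)$ preserves each $\mathcal K_{\le k}$, and hence each $\mathcal K_k$. It acts on $\mathcal K_k$ as $(-1)^k$, because it does so modulo $\mathcal K_{\le k-1}$. It also anticommutes with $U_g$. Thus
$$U_g=M_g+M_{-g}^*,\qquad M_g\mathcal K_k\subset\mathcal K_{k+1}.$$

Comparing degrees in $U_{-g}U_g=1$ gives
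$$M_{-g}M_g=0,\qquad M_g^*M_g+M_{-g}M_{-g}^*=1.$$
Multiplying the second identity on the left by $M_g$ gives $M_gM_g^*M_g=M_g$. So $E_g=M_gM_g^*$ is the orthogonal projection onto the range of $M_g$, and it preserves each $\mathcal K_k$. Moreover $U_g(1-E_{-g})=U_gM_g^*M_g=M_g$. Therefore
$$E_g\mathcal K_0=0,\qquad U_g(1-E_{-g})\mathcal K_k=E_g\mathcal K_{k+1}.\tag{5}$$

### 3.2 The projections are almost orthogonal

Put $\delta_k=(2k+1)/N$.

**Lemma 4.** *If $g\ne h$, then $\|E_gE_h\|\le6\delta_k$ on $\mathcal K_k$.*

*Proof.* We transfer Lemma 1 to the group by means of a differential operator that is symmetric for both Gaussian and Haar measure.

*(a) Gaussian matrices.* Give $M_N(\mathbb F)$ the real inner product $(A,B)=\operatorname{Re}\sum_{\mu,\nu}\overline{A_{\mu\nu}}B_{\mu\nu}$. Let $Z_1,\dots,Z_r\in M_N(\mathbb F)$ have independent centered Gaussian real coordinates of variance $1/(\beta N)$, and put $Z_{-i}=Z_i^*$.

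Write $Z_g=\sum_ax_aA_{ga}$ with $x$ standard Gaussian, so that $A_{-g,a}=A_{ga}^*$. For each $g$, the nonzero $A_{ga}$ form an orthogonal real basis of $M_N(\mathbb F)$, with $(A_{ga},A_{ga})=1/(\beta N)$.

These matrices satisfy (1). First, $\mathbf EZ_g^*Z_h$ equals $1$ if $h=g$, equals $(2/\beta-1)/N$ if $h=-g$, and vanishes otherwise. Second, the Hilbert–Schmidt bound holds with constant $n/(\beta N^2)\le1/N$ for real $c_a$, and hence with $2/N$ for complex $c_a$.

Define $\mathcal H_k$ and $L_g=\sum_aA_{ga}\partial_a^*$ as in Step 1. We regard elements of $\mathcal H_k$ as polynomials in $(Z_1,\dots,Z_r)$. Let $\pi:\mathcal H_k\to\mathcal K_k$ be restriction to $\Gamma^r$, followed by orthogonal projection. Modulo lower degrees, $\pi$ is restriction and $L_g$ is multiplication by $Z_g$. Hence
$$\pi\text{ is onto},\qquad\pi L_g=M_g\pi.\tag{6}$$

*(b) The operator.* Define
$$Q_g=\sum_a(Z_gA_{ga}^*-A_{ga}Z_g^*)\partial_a=\sum_{a,b}(A_{gb}A_{ga}^*-A_{ga}A_{gb}^*)\,x_b\partial_a.$$
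The last coefficient is antisymmetric in $a,b$, so we may replace $x_b$ by $x_b-\partial_b=\partial_b^*$. Using (2) and $\sum_aA_{ga}A_{ga}^*=1$, we get
$$Q_g=L_gL_g^*+1-L_{-g}^*L_{-g}.$$
Thus $Q_g$ is self-adjoint on $\mathcal H_k$. There Lemma 1 gives
$$\|Q_g-L_gL_g^*\|\le\delta_k,\qquad Q_g+Q_h\le1+4\delta_k.\tag{7}$$
For the second bound, let $R=[L_g\ L_h]:\mathcal H_{k-1}^{\oplus2}\to\mathcal H_k$. Then $\|L_gL_g^*+L_hL_h^*\|=\|R^*R\|\le1+2\delta_k$.

*(c) Its restriction to the group.* Let $S$ run over the standard orthonormal real basis of the skew-adjoint matrices in $M_N(\mathbb F)$. For any $B\in M_N(\mathbb F)$ we have $B-B^*=2\sum_S(S,B)S$. Take $B=A_{ga}Z_g^*$, and note that $(S,A_{ga}Z_g^*)=(SZ_g,A_{ga})$. This gives
$$Q_g=-\frac2{\beta N}\sum_SS\,\partial_{g,S},\qquad\partial_{g,S}=\beta N\sum_a(SZ_g,A_{ga})\,\partial_a.$$

Here $\partial_{g,S}$ is the derivative along the flow $Z_g\mapsto e^{\tau S}Z_g$. This flow preserves $\Gamma^r$ and its Haar measure. So $Q_g$ induces an operator $\bar Q_g$ on $\mathcal K$. It is symmetric, because $S$ and $\partial_{g,S}$ commute and are both skew-symmetric on $\mathcal K$. It preserves each $\mathcal K_{\le k}$, and hence each $\mathcal K_k$. It follows that $\pi Q_g=\bar Q_g\pi$.

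Taking adjoints here and in (6), we find that $\pi^*:\mathcal K_k\to\mathcal H_k$ is injective and
$$Q_g\pi^*=\pi^*\bar Q_g,\qquad L_g^*\pi^*=\pi^*M_g^*.\tag{8}$$

Summing over the off-diagonal and diagonal basis elements gives $-\sum_SS^2=\beta(N-1)/2+\beta-1$. So $Q_g$, applied to the matrix function $Z_g$, gives $\theta Z_g$, where
$$\theta=1+\frac{1-2/\beta}N,\qquad|\theta-1|\le\frac1N.$$
For unitary $Z$ we have $(ZA^*-AZ^*)Z=-Z(Z^*A-A^*Z)$. The product rule therefore gives the operator identity
$$\bar Q_gU_g=U_g(\theta-\bar Q_{-g}).\tag{9}$$

*(d) Comparison with $E_g$.* The degree-raising part of (9) is $\bar Q_gM_g=M_g(\theta-\bar Q_{-g})$. So $\bar Q_g$ preserves the range of $M_g$, and therefore commutes with $E_g$. We examine its eigenvalues on the kernel and on the range of $E_g$.

Let $f\in(1-E_g)\mathcal K_k$ be an eigenvector of $\bar Q_g$ with eigenvalue $\lambda$. By (8), $\pi^*f\ne0$ is an eigenvector of $Q_g$ with the same eigenvalue, and $L_g^*\pi^*f=0$. Hence $|\lambda|\le\delta_k$ by (7).

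Next let $k\ge1$. By (5) and (9), the restriction of $\bar Q_g$ to $E_g\mathcal K_k$ is unitarily equivalent to the restriction of $\theta-\bar Q_{-g}$ to $(1-E_{-g})\mathcal K_{k-1}$. By the previous paragraph, its eigenvalues are within $1/N+\delta_{k-1}\le\delta_k$ of $1$.

Thus $\|\bar Q_g-E_g\|\le\delta_k$ on $\mathcal K_k$. By (8), every eigenvalue of $\bar Q_g+\bar Q_h$ on $\mathcal K_k$ is an eigenvalue of $Q_g+Q_h$ on $\mathcal H_k$. Now (7) yields
$$E_g+E_h\le1+6\delta_k\quad\text{on }\mathcal K_k.$$

Finally, take unit vectors $f\in E_g\mathcal K_k$ and $f'\in E_h\mathcal K_k$. The sum of the projections onto $f$ and $f'$ has norm $1+|\langle f,f'\rangle|$ and is at most $E_g+E_h$. So $|\langle f,f'\rangle|\le6\delta_k$. ∎

### 3.3 The free model

**Lemma 5.** *Let $K\ge1$ be an integer with $\eta:=288rK/N\le1$. There are a Hilbert space $\mathcal W$ and an isometry $J:\mathcal K_{\le K}\to\ell^2(F_r)\otimes\mathcal W$ such that, for all $g$,*
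$$\|JU_g-u_gJ\|\le\eta\quad\text{on }\mathcal K_{\le K-1}.$$

*Proof.* Put $\delta=\eta/8=36rK/N$, and fix $k\le K$. Let $R:\bigoplus_gE_g\mathcal K_k\to\mathcal K_k$ be the summation map. Lemma 4 gives $\|R^*R-1\|\le2r\cdot6\delta_k\le\delta$.

By (P), $R$ is within $\delta$ of an isometry. Let $V_g$ be its $g$-th component, extended by zero on $(1-E_g)\mathcal K_k$. Then $\|V_g-E_g\|\le\delta$. So the projections $F_g=V_gV_g^*$ are mutually orthogonal, and $\|F_g-E_g\|\le2\delta$.

The operator
$$Y=F_gE_g+(1-F_g)(1-E_g)=1+(2F_g-1)(E_g-F_g)$$
satisfies $\|Y-1\|\le2\delta<1$ and $YE_g=F_gY$. In particular $Y^*Y$ commutes with $E_g$. So the unitary $O_g=Y(Y^*Y)^{-1/2}$ on $\mathcal K_k$ satisfies
$$O_gE_g=F_gO_g,\qquad\|O_g-1\|\le4\delta.$$
On $\mathcal K_k$ with $k>K$, set $F_g=E_g$ and $O_g=1$.

Define unitaries $W_g=O_gU_gO_{-g}^*$ on $\mathcal K$. Since $W_{-g}=W_g^*$, they define a representation of the free group. Also $\|W_g-U_g\|\le8\delta=\eta$, and (5) holds with $W_g,F_g$ in place of $U_g,E_g$.

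Put $\mathcal W_k=\mathcal K_k\ominus\bigoplus_gF_g\mathcal K_k$ for $k\le K$. For $k<K$, relation (5) now reads
$$F_g\mathcal K_{k+1}=W_g\Big(\mathcal W_k\oplus\bigoplus_{h\ne-g}F_h\mathcal K_k\Big).$$
By induction on $k\le K$, the space $F_g\mathcal K_k$ is the orthogonal sum of the spaces $W_w\mathcal W_{k-|w|}$, over the reduced words $w$ of length at most $k$ that begin with $g$. Hence
$$\mathcal K_k=\bigoplus_{w\text{ reduced},\ |w|\le k}W_w\mathcal W_{k-|w|}\qquad(k\le K).$$
Let $\mathcal W=\bigoplus_{k\le K}\mathcal W_k$ and $J(W_w\xi)=e_w\otimes\xi$. Then $J$ is an isometry, and $JW_g=u_gJ$ on $\mathcal K_{\le K-1}$. The lemma follows from $\|W_g-U_g\|\le\eta$. ∎

### 3.4 Conclusion

Put $\rho=\|P(u)\|$ and $\Lambda=576qr(2r)^q$, and let $q\le K\le N/\Lambda$. Write $P(u)=\sum_wB_w\otimes u_w$, summing over reduced words of length at most $q$. Then also $P(U)=\sum_wB_w\otimes U_w$. There are at most $2(2r)^q$ such words. Each $B_w$ is a block of $P(u)$, so $\|B_w\|\le\rho$.

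By Lemma 5 and the telescoping identity in Step 3, $\|JU_w-u_wJ\|\le|w|\eta$ on $\mathcal K_{\le K-|w|}$. Summing over $w$ gives
$$\|P(U)f\|\le\Big(1+\frac{\Lambda K}N\Big)\rho\,\|f\|\qquad\text{for all }f\in\mathbb C^D\otimes\mathcal K_{\le K-q}.$$
This is the analogue of (3). Step 4 used only (3) and the fact that the entries of $X$ have degree at most $q$. It therefore applies with $\mathcal K$ in place of $\mathcal H$, and proves Theorem B with $1/c=2q\Lambda$. ∎
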